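# A gap below Higman's bound: there are no generalized quadrangles of order (4,11) or (4,12)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no generalized quadrangle of order $(s,s^2-s)$ with $s\ge 3$, and none of order $(s,s^2-s-1)$ with $s\ge4$. Hence a generalized quadrangle of order $(s,t)$ with $s\ge4$ satisfies $t=s^2$ or $t\le s^2-2s$. This settles the two smallest open orders, $(4,11)$ and $(4,12)$, and determines all orders of finite generalized quadrangles with five points on a line. The proof uses the Norton algebra of the collinearity graph. It needs no symmetry assumption and no computer.

## 1. Introduction

A *generalized quadrangle of order $(s,t)$*, or $\mathrm{GQ}(s,t)$, is a finite point-line geometry with the following properties, where $s,t\ge1$.

- Every line has $s+1$ points, and every point is on $t+1$ lines.
- Two points are on at most one line.
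- A point not on a line $\ell$ is collinear with exactly one point of $\ell$.

The basic existence problem is to decide which orders occur.

### Previous results

The classical necessary conditions for $s,t>1$ are that $s+t$ divides $st(s+1)(t+1)$, and Higman's inequalities $t\le s^2$ and $s\le t^2$ [7]; see [10, 1.2.2 and 1.2.3]. They imply that
$$t=s^2\quad\text{or}\quad t\le s^2-s$$
[10, 1.2.5]. The orders $(s,s^2-s)$ and $(s,s^2-s-1)$ pass these tests for every $s\ge3$.

Dixmier and Zara proved that there is no $\mathrm{GQ}(3,6)$; see [10, Chapter 6]. Haemers [6] extended this to all strongly regular graphs with the same parameters. To my knowledge, $(3,6)$ was the only order with $s,t>1$ that passes the classical tests and had been excluded.

The smallest open orders were $(4,11)$ and $(4,12)$ [10, Chapter 6]. Later results required extra structure. Adm et al. [1] studied ovoids in a hypothetical $\mathrm{GQ}(s,s^2-s)$. Afton and Swartz [2] proved that a $\mathrm{GQ}(4,12)$ can be neither point-transitive nor line-transitive.

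### New results

**Theorem 1.** Let $s\ge 2$.

1. A $\mathrm{GQ}(s,s^2-s)$ exists if and only if $s=2$.
2. A $\mathrm{GQ}(s,s^2-s-1)$ exists if and only if $s\in\{2,3\}$.

**Theorem 2.** If a $\mathrm{GQ}(s,t)$ exists with $s\ge2$, then
$$t=s^2,\qquad\text{or}\qquad t\le s^2-2s,\qquad\text{or}\qquad (s,t)\in\{(2,1),(2,2),(3,5)\}.$$

The bound $s^2-2s$ is attained by the classical quadrangles of orders $(3,3)$ and $(4,8)$. Both theorems have duals, obtained by exchanging $s$ and $t$.

**Corollary 3.** A $\mathrm{GQ}(4,t)$ exists if and only if $t\in\{1,2,4,6,8,16\}$.

The starting point of this work was the paper of Mohammadian and Tayfeh-Rezaie [9] on diamond-free strongly regular graphs with parameters
$$\big((n^2+3n-\lambda)^2,\ n(n^2+3n-\lambda+1),\ \lambda,\ n(n+1)\big),\qquad n\ge1. \tag{1}$$
These are collinearity graphs of partial quadrangles [4], and they necessarily have $\lambda\le n$. Bondarenko and Radchenko [3] settled the case $\lambda=1$. The paper [9] treats $\lambda=2$ under an extra hypothesis, by a method that requires $\lambda\le n-1$. Theorem 1 settles the extremal case $\lambda=n$ for every $\lambda$.

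**Corollary 4.** A diamond-free strongly regular graph with parameters (1) and $\lambda=n$ exists if and only if $n\in\{1,2\}$.

### Method

As in [3], we represent the points by vectors in the eigenspace of the smallest eigenvalue. This space carries a commutative product, the Norton product of Cameron, Goethals and Seidel [5], which is usually not associative.

In both families of Theorem 1 we derive from it an algebra with identity in which the points give orthogonal projections. Lemma 6 shows that these projections commute. The trace of a product of two of them must therefore be an integer, and this forces $s$ to be small.

### Notation

All vector spaces are finite-dimensional real inner product spaces, and all projections are orthogonal. We write $x\otimes y$ for the operator $z\mapsto\langle y,z\rangle x$. The *compression* of an operator $M$ to a subspace $W$ is $PM|_W$, where $P$ is the projection onto $W$. For points, $a\sim b$ means that $a$ and $b$ are distinct and collinear. Non-collinear points are always distinct.

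## 2. The Norton product of a generalized quadrangle

Let $X$ be the point set of a $\mathrm{GQ}(s,t)$ with $s\ge2$ and $t<s^2$. The collinearity graph is strongly regular with parameters
$$\big((s+1)(st+1),\ s(t+1),\ s-1,\ t+1\big).$$
Its adjacency matrix $A$ has eigenvalues $s(t+1)$, $s-1$ and $-t-1$. With $J$ the all-one matrix, put
$$G=\frac{(s^2-1)I-(s+1)A+J}{s^2},\qquad \rho=\frac{(s+1)(s+t)}{s^2}.$$
The matrix $G$ vanishes on the first two eigenspaces of $A$ and acts as $\rho$ on the third. Its diagonal entries are $1$. So $G$ is the Gram matrix of unit vectors spanning a space $V$ of dimension
$$m=\frac{|X|}{\rho}=\frac{s^2(st+1)}{s+t}. \tag{2}$$

We identify each point with its vector. Thus $\langle a,b\rangle$ is $1$, $-1/s$ or $1/s^2$, according as $a=b$, $a\sim b$, or $a$ and $b$ are non-collinear. From these inner products and from $GJ=0$ and $G^2=\rho G$ we get
$$\sum_{c\in\ell}c=0\ \text{ for each line }\ell,\qquad \sum_{c\in X}c=0,\qquad \sum_{c\in X}c\otimes c=\rho I. \tag{3}$$

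Fix a point $a$. For $c\sim a$ put $c'=c+a/s$. These vectors are orthogonal to $a$, they sum to zero, and $\langle c',d'\rangle=\langle c,d\rangle-1/s^2$. Their Gram matrix is therefore block diagonal, with one $s\times s$ block $\frac{s+1}{s}(I-\frac1sJ)$ for each line through $a$.

Let $Y_a$ be the span of the vectors $c'$, and let $Q_a$ be the projection onto $Y_a$. The Gram matrix is $\frac{s+1}{s}$ times a projection of rank $(t+1)(s-1)$. Hence
$$\dim Y_a=(t+1)(s-1),\qquad \sum_{c\sim a}c'\otimes c'=\frac{s+1}{s}\,Q_a. \tag{4}$$
Define $Z_a$ by the orthogonal decomposition
$$V=\mathbb Ra\oplus Y_a\oplus Z_a .$$
Note that $Z_a$ is orthogonal to every point collinear with $a$.

For $x\in V$ define a self-adjoint operator on $V$ by
$$T_x=\kappa\sum_{c\in X}\langle x,c\rangle\,c\otimes c,\qquad \kappa=\frac{s^4}{(s+1)(s^2-t)}. \tag{5}$$
The trilinear form $\langle T_xy,z\rangle$ is symmetric in $x,y,z$. In particular $T_xy=T_yx$. Up to a scalar, this is the Norton product of $x$ and $y$.

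**Lemma 5.** For a point $a$, the operator $T_a$ acts on $\mathbb Ra$, $Y_a$ and $Z_a$ as the scalars
$$s-1,\qquad -1,\qquad \frac{s+t}{s^2-t},$$
respectively. For all $x,y\in V$,
$$\operatorname{tr}T_x=0,\qquad \operatorname{tr}(T_xT_y)=\kappa\rho(s-1)\langle x,y\rangle. \tag{6}$$

*Proof.* By (4),
$$\sum_{c\sim a}c\otimes c=\frac{s+1}{s}Q_a+\frac{t+1}{s}\,a\otimes a.$$
Using the definition of $G$ and (3), we find
$$
\begin{aligned}
\kappa^{-1}T_a&=\frac1{s^2}\Big((s^2-1)\,a\otimes a-(s+1)\sum_{c\sim a}c\otimes c+\rho I\Big)\\
&=\frac{s+1}{s^4}\Big((s+t)I-s(s+1)Q_a+\big(s^2(s-1)-s(t+1)\big)\,a\otimes a\Big).
\end{aligned}
$$
The operator in the last bracket acts on the three summands as $(s-1)(s^2-t)$, $-(s^2-t)$ and $s+t$. This proves the first assertion.

Next, $\operatorname{tr}T_x=\kappa\sum_c\langle x,c\rangle=0$. Finally, for a point $c$ we have $\langle T_yc,c\rangle=\langle T_cc,y\rangle=(s-1)\langle c,y\rangle$. Hence
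$$\operatorname{tr}(T_xT_y)=\kappa\sum_c\langle x,c\rangle\langle T_yc,c\rangle=\kappa\rho(s-1)\langle x,y\rangle.\qquad\square$$

## 3. A commutation lemma

**Lemma 6.** Let $\mathcal A$ be an inner product space with a commutative bilinear product, not assumed associative. Suppose that the product has an identity $e$ and that $\langle xy,z\rangle$ is symmetric in $x,y,z$. Write $L_x$ for the self-adjoint operator $y\mapsto xy$, and $\bar x$ for the projection of $x$ onto $e^\perp$. Let $S\subseteq\mathcal A$ satisfy the following conditions.

- **(a)** For each $u\in S$, the operator $L_u$ is a projection.
- **(b)** For each $x\in\mathcal A$, the compression of $L_x$ to $e^\perp$ is a linear combination of the operators $\bar u\otimes\bar u$ with $u\in S$.

Then $L_u$ commutes with $L_x$ for all $u\in S$ and $x\in\mathcal A$. In particular, $\operatorname{tr}(L_uL_{u'})$ is a non-negative integer for all $u,u'\in S$.

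*Proof.* Let $(f_i)$ be an orthonormal basis of $\mathcal A$ and write $L_i=L_{f_i}$. For an operator $M$ put
$$H(M)=\sum_iL_iML_i .$$
Since $L_ix=L_xf_i$, we have
$$H(x\otimes y)=\sum_i(L_xf_i)\otimes(L_yf_i)=L_xL_y .$$
Hence $H(e\otimes y)=H(y\otimes e)=L_y$ for all $y$. By (a), also $H(u\otimes u)=L_u$ for $u\in S$.

A self-adjoint operator whose compression to $e^\perp$ is zero has the form $e\otimes y+y\otimes e$. So by (b), each $L_x$ can be written as
$$L_x=\sum_{u\in S}\alpha_u\,u\otimes u+e\otimes y+y\otimes e .$$
It follows that $H(L_x)=L_{x^*}$ for some $x^*\in\mathcal A$. Taking $x=e$ gives an element $k$ with
$$\sum_iL_i^2=H(I)=L_k .$$
To find $x^*$ in general, apply $H(L_x)$ to $e$:
$$x^*=\sum_iL_iL_xf_i=\sum_iL_i^2x=kx .$$
Thus $H(L_x)=L_{kx}$. We also have
$$\operatorname{tr}(L_xL_y)=\sum_i\langle L_ix,L_iy\rangle=\langle kx,y\rangle .$$

Now let $u\in S$. In the Hilbert–Schmidt norm,
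$$
\begin{aligned}
\sum_i\|(I-L_u)L_iL_u\|^2&=\operatorname{tr}\big(L_uH(I)\big)-\operatorname{tr}\big(L_uH(L_u)\big)\\
&=\operatorname{tr}(L_uL_k)-\operatorname{tr}(L_uL_{ku})\\
&=\langle L_uk,k\rangle-\langle L_uk,L_uk\rangle=0,
\end{aligned}
$$
because $L_u$ is a projection. So each $L_i$ preserves the image of $L_u$. Being self-adjoint, $L_i$ then commutes with $L_u$, and by linearity so does every $L_x$.

A product of two commuting projections is a projection, and its trace is its rank. $\square$

## 4. The order $(s,s^2-s)$

Suppose that $t=s^2-s$. Then $m=s^3-s^2+1$ and $\kappa\rho=s^3$. By Lemma 5, $T_a$ acts on $\mathbb Ra$, $Y_a$ and $Z_a$ as $s-1$, $-1$ and $s$.

Form the orthogonal sum $\mathcal A=\mathbb Re\oplus V$, where $\langle e,e\rangle=1/s$. Declare $e$ to be the identity, and put
$$xy=T_xy+s\langle x,y\rangle e\qquad(x,y\in V).$$
For $x,y\in V$ we have $\langle xy,e\rangle=\langle x,y\rangle=\langle ex,y\rangle$ and $\langle ee,x\rangle=0=\langle ex,e\rangle$. So $\langle xy,z\rangle$ is symmetric on all of $\mathcal A$.

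Let $S$ consist of the elements
$$u_a=\frac{e+a}{s+1},\qquad a\in X.$$
We check the two conditions of Lemma 6.

**(a)** The operator $L_{u_a}$ is $0$ on $Y_a$ and the identity on $Z_a$. From $aa=(s-1)a+se$ we get $u_au_a=u_a$. So $L_{u_a}$ fixes $u_a$ and kills $e-u_a$. These two vectors span $\mathbb Re\oplus\mathbb Ra$. Hence $L_{u_a}$ is a projection.

**(b)** Here $e^\perp=V$ and $\bar u_a=a/(s+1)$. The compression of $L_e$ is $I$, and that of $L_x$ for $x\in V$ is $T_x$. By (3) and (5), both are linear combinations of the operators $a\otimes a$.

By Lemma 6, $\operatorname{tr}(L_{u_a}L_{u_b})$ is an integer for all points $a,b$. We now compute it.

For $x\in V$ we have $L_x=T_x+s(e\otimes x+x\otimes e)$, where $T_x$ is extended by $T_xe=0$. So for $x,y\in V$, equation (6) gives $\operatorname{tr}L_x=0$ and
$$\operatorname{tr}(L_xL_y)=\big(s^3(s-1)+2s\big)\langle x,y\rangle=s(m+1)\langle x,y\rangle .$$
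Also $\dim\mathcal A=m+1=(s+1)(s^2-2s+2)$. For non-collinear points $a$ and $b$ we obtain
$$\operatorname{tr}(L_{u_a}L_{u_b})=\frac{(m+1)\big(1+s\langle a,b\rangle\big)}{(s+1)^2}=s-2+\frac2s .$$
This is an integer only for $s=2$. Since a $\mathrm{GQ}(2,2)$ exists, Theorem 1(1) is proved. $\square$

## 5. The order $(s,s^2-s-1)$

Suppose that $t=s^2-s-1$, and put $r=t+1=s(s-1)$. Then $s+t=s^2-1$ and $st+1=(s-1)(s^2-1)$, so
$$m=\kappa\rho=sr .$$
For a point $a$, let $U_a=\mathbb Ra\oplus Z_a=Y_a^\perp$, and let $P_a$ be the projection onto $U_a$. By (4) and Lemma 5,
$$\dim U_a=r,\qquad T_a=sP_a-I. \tag{7}$$
We shall apply Lemma 6 to $U_a$.

### 5.1. The subalgebra at a point

The next proof is the Naimark complement construction, which is standard in the study of projections with scalar sum; compare [8].

**Lemma 7.** If $a\sim b$, then $P_aP_bP_a=s^{-2}P_a$.

*Proof.* Let $\ell$ be the line through $a$ and $b$. By (3) we have $\sum_{c\in\ell}T_c=0$. So (7) gives $\sum_{c\in\ell}P_c=\frac{s+1}{s}I$.

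Let $E$ be the external orthogonal direct sum of the spaces $U_c$ for $c\in\ell$, and let $\sigma:E\to V$ be the summation map. Then $\sigma\sigma^*=\frac{s+1}{s}I$. Hence $\frac{s}{s+1}\sigma^*\sigma$ is a projection of rank $sr$ on a space of dimension $(s+1)r$. It follows that
$$R=(s+1)I-s\,\sigma^*\sigma$$
has rank $r$.

The block submatrix of $R$ on $U_a\oplus U_b$ is
$$\begin{pmatrix}I&-sP_a|_{U_b}\\-sP_b|_{U_a}&I\end{pmatrix}.$$
It has rank at most $r$, and its lower right block already has rank $r$. So the Schur complement $I-s^2P_aP_b|_{U_a}$ is zero. $\square$

**Lemma 8.** For $x\in U_a$, the operator $T_x$ preserves $U_a$. Moreover,
$$P_aT_yP_a=T_{P_ay}P_a\qquad(y\in V), \tag{8}$$
$$\operatorname{tr}\big(T_xT_y|_{U_a}\big)=r(s-1)^2\langle x,y\rangle\qquad(x,y\in U_a). \tag{9}$$

*Proof.* For $c\sim a$, Lemma 7 and (7) give $P_aT_cP_a=-\frac{s-1}{s}P_a$. Also $P_aT_aP_a=(s-1)P_a$. Hence $P_aT_yP_a=0$ for $y=c+a/s$, and therefore for every $y\in Y_a$.

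So $\langle T_xz,y\rangle=\langle T_yx,z\rangle=0$ whenever $x,z\in U_a$ and $y\in Y_a$. This shows that $T_x$ preserves $U_a$. Writing $y=P_ay+Q_ay$ now gives (8).

By (7), each point $c$ satisfies $T_c^2=(s-2)T_c+(s-1)I$. For $x,y\in U_a$, the symmetry of the trilinear form and (3) give
$$
\begin{aligned}
\operatorname{tr}(T_aT_xT_y)&=\kappa\sum_c\langle a,c\rangle\langle T_xc,T_yc\rangle
=\kappa\sum_c\langle a,c\rangle\langle T_c^2x,y\rangle\\
&=\kappa\rho(s-2)\langle T_ax,y\rangle=(s-2)(s-1)m\langle x,y\rangle .
\end{aligned}
$$
By (6), $\operatorname{tr}(T_xT_y)=(s-1)m\langle x,y\rangle$. Since $P_a=(T_a+I)/s$, adding these two traces and dividing by $s$ gives (9). $\square$

Thus $U_a$ is an algebra under the product $xy=T_xy$, with identity $e_a=a/(s-1)$.

### 5.2. Projections from pairs of points

Let $a$ and $b$ be non-collinear. By (7), the relation $T_ab=T_ba$ says that $sP_ab+a=sP_ba+b$. We can therefore define
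$$u_{ab}=\frac{sP_ab+a}{s^2-1}=\frac{sP_ba+b}{s^2-1}\ \in\ U_a\cap U_b .$$

**Lemma 9.** The restriction of $T_{u_{ab}}$ to $U_a$ is a projection of rank $s-1$.

*Proof.* Write $u=u_{ab}$ and $w=(s^2-1)u$. By Lemma 8, $T_u$ preserves both $U_a$ and $U_b$. By (7) and (8),
$$T_uP_a=\frac{sP_aT_bP_a+(s-1)P_a}{s^2-1}=\frac{s^2P_aP_bP_a-P_a}{s^2-1}.$$
So $T_u$ is the identity on $U_a\cap U_b$. Let $d=\dim(U_a\cap U_b)$.

We have $\langle w,a\rangle=s\langle b,a\rangle+1=(s+1)/s$, and likewise $\langle w,b\rangle=(s+1)/s$. Since $w\in U_a$, it follows that
$$\langle w,w\rangle=s\langle w,b\rangle+\langle w,a\rangle=\frac{(s+1)^2}{s}.$$
Hence
$$\langle u,u\rangle=\langle u,e_a\rangle=\frac1{s(s-1)^2}.$$
By (9),
$$\operatorname{tr}(T_u|_{U_a})=\operatorname{tr}(T_u^2|_{U_a})=s-1, \tag{10}$$
and the same holds on $U_b$. In particular $d\le s-1$. On the whole of $V$, equation (6) gives
$$\operatorname{tr}T_u=0,\qquad\operatorname{tr}T_u^2=s .$$

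By inclusion–exclusion, both $T_u$ and $T_u^2$ have trace $2(s-1)-d$ on the invariant subspace $U_a+U_b$. Let $C$ be the restriction of $T_u$ to $(U_a+U_b)^\perp$. Then
$$\operatorname{tr}C=d-2(s-1),\qquad \operatorname{tr}C^2=d-(s-2).$$
The first number is negative, so $C\ne0$. As $C$ is self-adjoint, the second number must then be positive. So $d>s-2$, and therefore $d=s-1$.

The eigenvalue $1$ on $U_a\cap U_b$ now accounts for all of $\operatorname{tr}(T_u^2|_{U_a})$ in (10). All remaining eigenvalues of $T_u|_{U_a}$ are therefore zero. $\square$

### 5.3. The divisibility condition

Fix a point $a$, and let $X_a$ be the set of the $s^2t$ points not collinear with $a$. For any point $c$, let $z_c$ be its projection onto $Z_a$. Then $z_c=0$ for $c\notin X_a$. For $b\in X_a$ we have $P_ab=a/s^2+z_b$, so
$$u_{ab}=\frac{e_a}{s}+\frac{s}{s^2-1}\,z_b. \tag{11}$$

Apply Lemma 6 to $\mathcal A=U_a$ and $S=\{u_{ab}:b\in X_a\}$. Condition (a) is Lemma 9. The orthogonal complement of $e_a$ in $U_a$ is $Z_a$, and by (5) the compression of $T_x$ to $Z_a$ is
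$$\kappa\sum_{c\in X_a}\langle x,c\rangle\,z_c\otimes z_c .$$
So condition (b) follows from (11).

We conclude that
$$\nu(b,c):=\operatorname{tr}\big(T_{u_{ab}}T_{u_{ac}}|_{U_a}\big)$$
is an integer for all $b,c\in X_a$. By (9) and (11),
$$\nu(b,c)=\frac{s-1}{s}+\gamma\langle z_b,z_c\rangle,\qquad\text{where }\gamma=\frac{s^3(s-1)}{(s+1)^2}. \tag{12}$$

**Lemma 10.** For all $b,c\in X_a$, the integer $(s+1)\nu(b,c)$ is divisible by $s-1$.

*Proof.* Let $p$ be the number of points $x$ with $x\sim a$, $x\sim b$ and $x\sim c$. For a point $x\sim a$ we have
$$\Big\langle x+\frac as,\ b\Big\rangle=\frac{s+1}{s^2}\Big(\frac1s-[x\sim b]\Big),$$
where $[x\sim b]$ is $1$ if $x\sim b$ and $0$ otherwise. There are $sr$ points $x\sim a$. Exactly $r$ of them are collinear with $b$, and exactly $r$ with $c$. So (4) gives
$$\langle Q_ab,c\rangle=\frac{s+1}{s^3}\Big(p-\frac rs\Big)=\frac{s+1}{s^3}(p-s+1).$$

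Write $\langle b,c\rangle=\big(1+(s+1)\varepsilon\big)/s^2$. Here $\varepsilon$ is $s-1$, $-1$ or $0$, according as $b=c$, $b\sim c$, or neither. Then
$$\langle z_b,z_c\rangle=\langle b,c\rangle-\frac1{s^4}-\langle Q_ab,c\rangle=\frac{s+1}{s^4}\big(s^2-1-sp+s^2\varepsilon\big).$$
Substituting in (12) gives
$$(s+1)\,\nu(b,c)=(s-1)(s+1-p+s\varepsilon).\qquad\square$$

**Lemma 11.** For each $b\in X_a$ there is a point $c\in X_a$ with $\nu(b,c)=1$.

*Proof.* All sums below run over $c\in X_a$. By (3),
$$\sum_cz_c=0,\qquad\sum_c\langle z_b,z_c\rangle^2=\rho\|z_b\|^2 .$$
Lemma 9 gives $\nu(b,b)=s-1$, so $\gamma\|z_b\|^2=(s-1)^2/s$ by (12). Also $\gamma\rho=s(s-1)^2$. Since $|X_a|=s^2t$, equation (12) yields
$$\sum_c\nu(b,c)=st(s-1),\qquad\sum_c\nu(b,c)^2=t(s-1)^2+(s-1)^4 .$$
Therefore
$$\sum_c\nu(b,c)\big(2-\nu(b,c)\big)=(s-1)\big((s+1)t-(s-1)^3\big).$$
This is positive, because $t=(s-1)^2+(s-2)\ge(s-1)^2$. The only integer $\nu$ with $\nu(2-\nu)>0$ is $\nu=1$. $\square$

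By Lemmas 10 and 11, $s-1$ divides $s+1$. Hence $s\in\{2,3\}$.

Conversely, the $3\times3$ grid is a $\mathrm{GQ}(2,1)$. A $\mathrm{GQ}(q-1,q+1)$ exists for every prime power $q$ [10, Chapter 3], and $q=4$ gives a $\mathrm{GQ}(3,5)$. This proves Theorem 1(2). $\square$

## 6. Proofs of Theorem 2 and the corollaries

*Proof of Theorem 2.* By (2), $s+t$ divides $s^2(st+1)$. Since $t\equiv-s\pmod{s+t}$, this gives
$$s+t\ \mid\ s^2(s^2-1). \tag{13}$$
By Higman's inequality $t\le s^2$, we need only consider $s^2-2s<t<s^2$. Put $j=s^2-s-t$. Then $|j|<s$ and $s+t=s^2-j$.

By (13), $s^2-j$ divides $j^2-j$. But $0\le j^2-j<s^2-j$, so $j\in\{0,1\}$. Theorem 1 now leaves only the orders $(2,2)$, $(2,1)$ and $(3,5)$. $\square$

*Proof of Corollary 3.* By Theorem 2, either $t=16$ or $t\le8$. In the latter case $t+4$ divides $240$ by (13), so $t\in\{1,2,4,6,8\}$.

All six values occur [10, Chapter 3]. Examples for $t=1,2,4,6,8,16$ are, respectively, the $5\times5$ grid, $H(3,4)$, $W(4)$, the Ahrens–Szekeres quadrangle $AS(5)$, $H(4,4)$ and $Q^-(5,4)$. $\square$

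*Proof of Corollary 4.* Take a diamond-free graph with parameters (1) and $\lambda=n$, and call its maximal cliques lines. Each edge is on exactly one line, and each line has $n+2$ points. A point off a line is adjacent to at most one point of that line.

The valency is $n(n+1)^2$, so each point is on $n(n+1)$ lines. This is also the number of common neighbours of two non-adjacent points. So a point not adjacent to $a$ has a neighbour on every line through $a$.

The geometry is therefore a $\mathrm{GQ}(s,s^2-s-1)$ with $s=n+1$. Conversely, the collinearity graph of such a quadrangle is diamond-free and has these parameters. Now apply Theorem 1(2). $\square$

## 7. Remarks

**The surviving examples.** The commuting projections can be seen in the quadrangles that do exist.

For $\mathrm{GQ}(2,2)$, the algebra of Section 4 is $\mathbb R^6$ with the coordinatewise product, and the $u_a$ are the indicator vectors of the fifteen 2-subsets of a 6-set. Non-collinear points correspond to pairs meeting in $s-2+2/s=1$ element. This is Sylvester's model of the quadrangle.

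For $\mathrm{GQ}(3,5)$, the algebra $U_a$ is again $\mathbb R^6$, and the 45 elements $u_{ab}$ run three times through the 2-subsets. The two sums in Lemma 11 are then $30$ and $36$, as the formulas predict.

**Scope.** Equation (4) uses the lines of the quadrangle. The proof therefore does not exclude non-geometric strongly regular graphs with parameters $(225,48,3,12)$ or $(245,52,3,13)$. It also does not address the case $\lambda=2$, $n=10$ of (1), which is left open in [9].
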